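\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\T{\mathbb T}
\def\cB{\mathcal B}\def\cF{\mathcal F}\def\cL{\mathcal L}
\def\cS{\mathcal S}\def\cX{\mathcal X}\def\fM{\mathfrak M}
\def\al{\alpha}\def\p{\partial}\def\ep{\varepsilon}\def\vt{\vartheta}
\def\<{\langle}\def\>{\rangle}
\def\id{\operatorname{id}}
\def\Im{\operatorname{Im}}\def\Re{\operatorname{Re}}

\title{Invariant tori in ultradifferentiable classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
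We determine the optimal arithmetic condition for the KAM theorem in
non-quasianalytic Roumieu classes. Invariant tori persist, and nearly constant
vector fields on the torus are linearizable, precisely when the cohomological
equation is solvable in the class. This confirms a conjecture of Bounemoura. The
same holds in many quasianalytic classes, including those of Denjoy. We
characterize the Denjoy--Carleman classes in which it holds by a growth condition
that involves towers of exponentials.
\end{abstract}

\maketitle

\section{Introduction}

Kolmogorov's theorem \cite{Kol} asserts that a non-degenerate invariant torus of
an analytic Hamiltonian system survives small perturbations if its frequency
vector $\al\in\R^d$ is Diophantine. Which frequencies are allowed depends on the
regularity of the system. Given a class of smooth functions, the problem is to
find all $\al$ for which the theorem holds in this class, the perturbed torus
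belonging to the class as well. The same question arises for the linearization of
vector fields close to $\al$ on $\T^d=(\R/2\pi\Z)^d$. The linear part of both
problems is the \emph{cohomological equation}
\begin{equation}\label{coh}
  \p_\al u=g-\<g\>,
\end{equation}
where $\p_\al=\al\cdot\nabla$ and $\<g\>$ is the mean of $g$ over $\T^d$. Its
solvability can be read off from the growth of
$\Psi(t):=\max\{|k\cdot\al|^{-1}: k\in\Z^d,\ 0<|k|\le t\}$.

In the analytic class \eqref{coh} is solvable if and only if
$\log\Psi(t)=o(t)$. The nonlinear problems are solvable under the stronger
Bruno--R\"ussmann condition $\int_1^\infty t^{-2}\log\Psi(t)\,dt<\infty$; see
\cite{Rus}. This condition is optimal for circle diffeomorphisms, by Yoccoz
\cite{Yoc}, but not on tori of higher dimension, by Argentieri and Corsi
\cite{AC}. In the Gevrey class of order $s>1$, Popov \cite{Pop} treated
Diophantine frequencies. Bounemoura and F\'ejoz \cite{BF1} proved Kolmogorov's
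theorem when $\int_1^\infty t^{-1-1/s}\log\Psi(t)\,dt<\infty$ (see also \cite{LG}
for vector fields), showed that the linear condition $\log\Psi(t)=o(t^{1/s})$ is
necessary, and asked for the optimal condition. Their memoir \cite{BF2} on general
ultradifferentiable classes leaves the analogous gap. Bounemoura \cite{Bou}
conjectured that, in every reasonable non-quasianalytic class, the condition which
is optimal for the linear problem is optimal for the nonlinear problems too. He
proved this for vector fields in Gevrey classes.

Our main result, Theorem \ref{main}, proves the conjecture for Hamiltonian systems
and for vector fields, in every dimension. It applies to all non-quasianalytic
Denjoy--Carleman classes $\cB^{\{M\}}$ which are stable under differentiation and
for which $M_k/k!$ is logarithmically convex, and to all non-quasianalytic classes
defined by a concave weight function. Moderate growth is not required. In fact,
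non-quasianalyticity can be replaced by a far weaker \emph{tower condition}
(Definition \ref{def:tower}), which holds, for instance, for $M_k=k!(\log k)^k$
and $M_k=k!(\log\log k)^k$. Theorem \ref{char} shows that this is the exact range
of validity: a Denjoy--Carleman class violates the tower condition if and only if
there is a frequency vector for which the linear problem is solvable and the
nonlinear ones are not.

The proof rests on the \emph{descendant} of a non-quasianalytic sequence. Rainer
and Schindl \cite{RS1} introduced it, following Petzsche \cite{Pet}, to measure
the loss of regularity in Whitney's extension theorem. We apply it to a sequence
formed from the small divisors of $\al$; it then measures the loss of analyticity
in Newton's scheme. From \cite{RS1} we also take the use of weight matrices and of
Taylor polynomials whose degree depends on the scale, a device due to Dyn'kin
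\cite{Dyn}. The reduction to analytic systems follows Moser \cite{Mos}, as in
\cite{Pop,Bou}. In Whitney's problem a class and its descendant agree only under
strong non-quasianalyticity, which holds for Gevrey classes. What takes us further
is that small divisors cluster (Lemma \ref{cluster}), so that their descendant is
much better than that of a general sequence.

Beurling classes are not treated here.

\section{Weights and spaces of functions}

Throughout, $d\ge2$ and $k\cdot\al\ne0$ for $k\in\Z^d\setminus\{0\}$. We use the
$\ell^1$-norm on $\Z^d$, the maximum norm on $\C^d$, and the corresponding
operator norm. The supremum norm on $\T_r:=\{|\Im\theta|<r\}$ is denoted by
$\|\cdot\|_r$, and $\|w\|_{r,1}:=\|w\|_r+\|Dw\|_r$. A holomorphic map is called
\emph{real} if it is real at real points. Diffeomorphisms of $\T^d$ are homotopic
to the identity. The symbol $\lesssim$ stands for an inequality up to a constant
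factor.

\subsection{Weight sequences}

By a \emph{weight sequence} we mean $M_k=k!\,m_k$, where
$m_k=\mu^*_1\cdots\mu^*_k$ and $1\le\mu^*_1\le\mu^*_2\le\cdots\to\infty$. It is
\emph{non-quasianalytic} if $\sum_k1/(k\mu^*_k)<\infty$. Put
\[
  h_m(t):=\inf_{k\ge0}m_kt^k,\qquad
  \Gamma_m(t):=\min\{k\ge0:\mu^*_{k+1}\ge1/t\}.
\]
The sequence $m_kt^k$ decreases up to $k=\Gamma_m(t)$, where the infimum is
attained. Hence
\begin{equation}\label{hGa}
  A^{\Gamma_m(At)}h_m(t)\le h_m(At),\qquad A\ge1.
\end{equation}
A \emph{weight matrix} is a non-empty family $\fM$ of weight sequences, any two
of which are comparable with respect to $\lesssim$. We always assume that it is
\emph{derivation closed}: for each $M\in\fM$ there are $\dot M\in\fM$ and $C$ with
$m_{k+1}\le C^{k+1}\dot m_k$ for all $k$.

\begin{definition}
A function $\phi:(0,1]\to[0,\infty)$ is \emph{negligible} if
$\phi(r)\lesssim h_m(Ar)$ for some $M\in\fM$ and $A>0$. A function
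$E:(0,1]\to[0,\infty)$ is a \emph{multiplier} if $E\phi$ is negligible whenever
$\phi$ is.
\end{definition}

Negligible functions are $O(r^p)$ for every $p$. Multipliers are stable under
sums, products, and substitutions $r\mapsto r/C$. Since $\fM$ is derivation
closed, $1/r$ is a multiplier.

\subsection{The tower condition}

Put $k^{[0]}:=k$ and $k^{[p+1]}:=2^{k^{[p]}}$.

\begin{definition}\label{def:tower}
A weight sequence satisfies the \emph{tower condition} if there is $p\ge1$ with
\begin{equation}\label{tower}
  \mu^*_{k^{[p]}}\ge\min\{2\mu^*_k,\,k\}\quad\text{for all large }k.
\end{equation}
A weight matrix satisfies it if all its members do.
\end{definition}

\begin{example}\label{ex}
Let $\log^{(p)}$ be the $p$-fold iterated logarithm. If
$\mu^*_k\gtrsim\log^{(p)}k$, then $\mu^*_{k^{[p+1]}}\ge k$ for large $k$, and the
tower condition holds. This covers all non-quasianalytic sequences, because
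$(\log k)/\mu^*_k\le\sum_{j\le k}1/(j\mu^*_j)$. Let $\log^*k$ be the number of
binary logarithms needed to bring $k$ down to at most $1$. Then
$\mu^*_k=2^{\log^*k}$ satisfies the tower condition, whereas
$\mu^*_k=(1+\log^*k)^a$ violates it for every $a>0$.
\end{example}

\begin{lemma}\label{towersum}
Let $M$ satisfy the tower condition. For each $\eta>0$ there is $P$ such that
$\sum_{p\ge P}1/\mu^*_{k^{[p]}}\le\eta\,(1/\mu^*_{2^k}+2^{-k})$ for all large $k$.
\end{lemma}

\begin{proof}
Let \eqref{tower} hold with $p_0$. For large $k$ we have $k^{[p+1]}\ge4k^{[p]}$.
So the decreasing sequence $y_p:=1/\mu^*_{k^{[p]}}+4/k^{[p]}$ satisfies
$y_{p+p_0}\le y_p/2$. Sum the geometric series, starting from $y_1$.
\end{proof}

\subsection{Ultradifferentiable functions}

For a smooth function on $\T^d$ or on $\T^d\times(-1,1)^d$ let
\[
  \|f\|_{M,\rho}:=\sup_{x,\beta}\frac{|\p^\beta f(x)|}{\rho^{|\beta|}M_{|\beta|}}.
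\]
The real functions of finite norm form a Banach space $\cB^M_\rho$, and
$\cB^{\{\fM\}}$ is the union of these spaces over $M\in\fM$ and $\rho>0$. For
$\fM=\{M\}$ we write $\cB^{\{M\}}$. As $m$ is logarithmically convex, these classes
are stable under composition, with uniform bounds on bounded sets, and under
inversion of diffeomorphisms; cf.\ \cite{Kom}. Cauchy's estimates give
\begin{equation}\label{cauchy}
  \|g\|_{M,\rho}\le\|g\|_r/h_m(\rho r).
\end{equation}

\begin{lemma}\label{sum}
Let $\phi$ be negligible and $c>0$. There are $\dot M\in\fM$ and $\sigma,C>0$ such
that $\|\sum_jg_j\|_{\dot M,\sigma}\le C$ whenever the $g_j$ are holomorphic with
$\|g_j\|_{c2^{-j}}\le\phi(2^{-j})$.
\end{lemma}

\begin{proof}
We have $\phi(r)\lesssim r\,h_{\dot m}(Ar)$ for suitable $\dot M$ and $A$. Thus
$|\p^\beta g_j|\lesssim2^{-j}(A/c)^{|\beta|}\dot M_{|\beta|}$ on $\T^d$.
\end{proof}

Let $W_r:=\{(\theta,I):|\Im\theta|<r,\ |\Im I|<r,\ |\Re I|<\frac12+r\}$, and let
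$|g|_r$ be the supremum over $W_r$ of the derivatives of $g$ of order at most $4$.

\begin{lemma}\label{approx}
Let $M$ be a weight sequence and $\rho>0$. There are $r_0,C>0$ such that for each
$f\in\cB^M_\rho$ there exist real holomorphic functions $f_r$,
$r=2^{-j}\le r_0$, with
\[
  |f_r|_r\le C\|f\|_{M,\rho},\qquad
  |f_r-f_{r/2}|_{r/2}\le Cr^{-C}h_m(Cr)\|f\|_{M,\rho},
\]
and $f_r\to f$ in $C^4(\T^d\times[-\frac12,\frac12]^d)$ as $r\to0$.
\end{lemma}

\begin{proof}
Assume $\|f\|_{M,\rho}=1$. Put $t:=16d\rho r$ and $p:=\Gamma_m(t)$, so that
$p\ge1$ for small $r$. On $W_{4r}$ define
\[
  G_r(x+iy):=\sum_{|\beta|<p}\p^\beta f(x)\frac{(iy)^\beta}{\beta!}.
\]
The part of degree $k$ in $y$ is at most $m_k(2d\rho|y|)^k\le2^{-k}m_kt^k$. Hence
$|G_r|\le2$. On $W_{2r}$ the difference $G_{r/2}-G_r$ consists of the parts with
$p\le k<\Gamma_m(t/2)$. These are at most
$2^{-k}m_k(t/2)^k\le2^{-k}m_p(t/2)^p$, so that $|G_{r/2}-G_r|\le2h_m(t)$. In
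$\bar\p G_r$ only derivatives of order $p$ survive, whence
$|\bar\p G_r|\lesssim p\,m_p(t/2)^{p-1}\lesssim h_m(t)/r$.

In the coordinates $(e^{i\theta_1},\dots,e^{i\theta_d},I)$ the set $W_{4r}$ is a
bounded pseudoconvex domain. By H\"ormander's theorem \cite[Theorem 4.4.2]{Hor}
there is $g_r$ with $\bar\p g_r=\bar\p G_r$ and
$\|g_r\|_{L^2}\lesssim\|\bar\p G_r\|_{L^2}$. The interior estimate
$|g_r|\lesssim r^{-2d}\|g_r\|_{L^2}+r\sup|\bar\p g_r|$ gives
$|g_r|\lesssim r^{-2d-1}h_m(t)$ on $W_{2r}$. We may replace $g_r(z)$ by its average
with $\overline{g_r(\bar z)}$. Then $f_r:=G_r-g_r$ is real holomorphic and tends to
$f$ at real points. Cauchy's estimates yield the second inequality. The remaining
assertions follow by summation.
\end{proof}

\section{The descendant of a frequency vector}

\subsection{The cohomological equation}

Put
\[
  \Lambda(r):=\sup_{k\ne0}\frac{e^{-r|k|}}{|k\cdot\al|}.
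\]

\begin{proposition}\label{linear}
Equation \eqref{coh} has a solution in $\cB^{\{\fM\}}$ for every
$g\in\cB^{\{\fM\}}$ if and only if $\Lambda$ is a multiplier.
\end{proposition}

\begin{proof}
For holomorphic $g$ the solution of mean zero satisfies
$\|u\|_{r/2}\lesssim r^{-d}\Lambda(r/4)\|g\|_r$. So the condition is sufficient,
by Lemmas \ref{approx} and \ref{sum}.

Conversely, fix $M\in\fM$ and $A>0$, and let
$w(k):=\sup_{0<r\le1}e^{-r|k|/2}h_m(Ar)$. Then $|k|^pw(k)\le(2A)^pM_p$, and so
$g:=\sum_{k\ne0}|k|^{-d-1}w(k)e^{ik\cdot\theta}$ belongs to $\cB^M_{2A}$. Let
$u\in\cB^{\dot M}_\sigma$ solve \eqref{coh}. Its Fourier coefficients satisfy
\[
  r^{d+1}\frac{e^{-r|k|}h_m(Ar)}{|k\cdot\al|}\lesssim|\hat u_k|
  \lesssim\dot m_p\Big(\frac{d\sigma p}{|k|}\Big)^p
\]
uniformly in $k\ne0$, $r\le1$, and $p\ge0$. Apply this to $lk$, where $l\ge1$ is
minimal with $rl|k|\ge p$. Since $rl|k|\le p+r|k|$ and $l\le2^p/r$, we get
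\[
  \frac{e^{-r|k|}h_m(Ar)}{|k\cdot\al|}\lesssim r^{-d-2}\,\dot m_p(2ed\sigma r)^p .
\]
Hence $\Lambda(r)h_m(Ar)\lesssim r^{-d-2}h_{\dot m}(2ed\sigma r)$, which is
negligible.
\end{proof}

\subsection{The descendant}

We record the small divisors in the increasing sequence
\[
  \nu_j:=\min\{|k|:k\ne0,\ |k\cdot\al|\le e^{-j}\},\qquad j\ge1.
\]
By Dirichlet's theorem, $\nu_j\lesssim e^j$. Moreover,
$\sum_j1/\nu_j=\int_1^\infty t^{-2}\lfloor\log^+\Psi(t)\rfloor\,dt$. Thus the
Bruno--R\"ussmann condition says that $\nu$ is non-quasianalytic in the sense of
\cite{RS1}; a similar observation is made in \cite{Bou}. In that case
\[
  \tau_j:=\frac j{\nu_j}+\sum_{l\ge j}\frac1{\nu_l}
\]
decreases to $0$, and $(\tau_1j/\tau_j)_j$ is the \emph{descendant} of $\nu$
\cite[Section 4.1]{RS1}. We shall work with its counting function, normalized as
\[
  \gamma(r):=\min\{j\ge1:\tau_j\le r\}.
\]

The linear problem controls $b(j):=\sup_{l\ge j}l/\nu_l$. For an arbitrary
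increasing sequence the sum in the next lemma can be as large as a multiple of
$j\,b(j)$.

\begin{lemma}\label{cluster}
We have $\sum_{j\le l<2^j}1/\nu_l\le C\,b(j)+2^{-j}$, where $C$ depends only on
$d$.
\end{lemma}

\begin{proof}
Let $T:=4^j$ and $Y:=(d+1)T^d$. Suppose that $k_0,\dots,k_d\in\Z^d\setminus\{0\}$
satisfy $|k_i|\le T$ and $|k_{i+1}\cdot\al|\le|k_i\cdot\al|/Y$. By Cramer's rule
there is a non-trivial relation $\sum c_ik_i=0$ with integers $|c_i|\le T^d$. For
the first $i$ with $c_i\ne0$ it gives $|k_i\cdot\al|\le dT^d|k_i\cdot\al|/Y$, which
is absurd. Consequently, the set $\{-\log|k\cdot\al|:0<|k|\le T\}$ is covered by
$d$ intervals of length $\log Y\lesssim j$.

The indices with $\nu_l>T$ contribute at most $2^{-j}$ to the sum. For each of the
other indices choose $k_l$ with $|k_l|=\nu_l$ and $x_l:=-\log|k_l\cdot\al|\ge l$.
Divide them into $d$ groups according to the interval containing $x_l$. Let $l_0$
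be the least index in a group and $l_1:=\lfloor x_{l_0}\rfloor\ge j$. Then
$\nu_{l_1}\le|k_{l_0}|=\nu_{l_0}$. So every $l$ in the group satisfies
$\nu_l\ge\nu_{l_1}$ and $l\le x_l\le l_1+1+\log Y\lesssim l_1$. The contribution of
the group is therefore $\lesssim l_1/\nu_{l_1}\le b(j)$.
\end{proof}

\begin{proposition}\label{key}
Let $\fM$ satisfy the tower condition. If $\Lambda$ is a multiplier, then
$\sum_j1/\nu_j<\infty$ and $2^{\gamma}$ is a multiplier.
\end{proposition}

\begin{proof}
Fix $M\in\fM$ and $A>0$. Since $e^{l-r\nu_l}\le\Lambda(r)$ for all $l$,
\begin{equation}\label{bLa}
  b(j)\le2r\quad\text{if }j\ge2\log\Lambda(r).
\end{equation}
For $r=\max\{1/\mu^*_k,2^{-k}\}$ we have $h_m(r)\ge r^k\ge2^{-k^2}$. As
$\Lambda h_m$ is bounded, \eqref{bLa} implies
\begin{equation}\label{bmu}
  b(2^k)\le2/\mu^*_k+2^{1-k}\quad\text{for large }k.
\end{equation}
Lemma \ref{cluster} gives $\tau_j\lesssim2^{-j}+\sum_{p\ge0}b(j^{[p]})$. We bound
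the terms with $p\le P$ by $b(j)$, and the others by \eqref{bmu} and Lemma
\ref{towersum}. For a suitable $P=P(M,A)$ we obtain
\[
  \tau_j\le C\big(b(j)+2^{-j}\big)+\frac1{2A\mu^*_{2^j}}\quad\text{for large }j.
\]
In particular, $\sum_j1/\nu_j<\infty$. The last term is at most $r/2$ if
$2^j>\Gamma_m(Ar)$. In view of \eqref{bLa},
\[
  2^{\gamma(r)}\lesssim\Lambda\big(r/(8C)\big)^2+r^{-1}+\Gamma_m(Ar).
\]
By \eqref{hGa}, $\Gamma_m(Ar)h_m(Ar/2)\le h_m(Ar)$. So $2^{\gamma(r)}h_m(Ar/2)$ is
negligible, and $M$ and $A$ were arbitrary.
\end{proof}

\section{A Newton scheme governed by the descendant}

Let $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and
$K_*(\theta):=(\theta,0)$. We consider maps $K=(\varphi,v)$ such that $K-K_*$ is
periodic. Such a map parameterizes an invariant torus of $H$ with frequency $\al$
if
\[
  \cF_H(K):=\nabla H\circ K+J\p_\al K
\]
vanishes. The Newton step below is that of the parameterization method
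\cite{LGJV}. The point is the dependence of the threshold on $r$.

\begin{proposition}\label{newton}
Assume $\sum_j1/\nu_j<\infty$. Let $L\ge1$ and let $Q$ be an invertible matrix.
There are $\eta\in(0,\frac14)$ and $C\ge1$ such that the following holds for
$0<r\le1$, with
\[
  E(r):=\exp\big(C\gamma(r/C)\big).
\]
Let $H$ be real holomorphic on $W_{2r}$, with derivatives up to order $3$ bounded
by $L$ and $|\<\p_I^2H(\cdot,0)\>-Q|\le\eta$. Let $K$ be real holomorphic with
$\|K-K_*\|_{r,1}\le\eta$ and $E(r)\|\cF_H(K)\|_r\le1$. Then there is a real
holomorphic $K'$ with
\[
  \cF_H(K')=0,\qquad\|K'-K\|_{r/2,1}\le\eta\,E(r)\|\cF_H(K)\|_r.
\]
\end{proposition}

\begin{proof}
\emph{One step.} Let $K$ be real with $\|K-K_*\|_{s,1}\le2\eta$, where $s\le r$.
Then $K(\T_s)\subseteq W_{2r}$. Put $F:=\cF_H(K)$, $\ep:=\|F\|_s$, and
\[
  \cL:=\nabla^2H\circ K+J\p_\al,\quad U:=DK,\quad
  V:=\begin{pmatrix}0\\(D\varphi)^{-T}\end{pmatrix},\quad\Omega:=U^TJU .
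\]
Then $\cL U=DF$, $U^TJV=1$, $V^TJV=0$, and
\[
  S:=V^T\cL V=(D\varphi)^{-1}(\p_I^2H\circ K)(D\varphi)^{-T}.
\]
For small $\eta$ the matrices $(U,V)$ and $\<S\>$ have uniformly bounded inverses.
The identity $Y_1^T\cL Y_2-(\cL Y_1)^TY_2=\p_\al(Y_1^TJY_2)$ gives
$U^T\cL V=(DF)^TV$ and the first formula in
\begin{equation}\label{Omega}
  \p_\al\Omega=U^TDF-(DF)^TU,\qquad\<\Omega\>=0.
\end{equation}
The second one holds because
$\Omega_{ab}=\p_b(v\cdot\p_a\varphi)-\p_a(v\cdot\p_b\varphi)$. It follows that
$\<U^TF\>=\<\nabla(H\circ K)\>+\<\Omega\>\al=0$. For $\Delta=U\xi+V\zeta$ we find
\begin{align*}
  U^T(\cL\Delta+F)&=(\p_\al\zeta+U^TF)+U^TDF\,\xi+(DF)^TV\zeta+\Omega\,\p_\al\xi,\\
  V^T(\cL\Delta+F)&=(S\zeta+V^TF-\p_\al\xi)+V^TDF\,\xi.
\end{align*}

Let $j\ge1$ and $1/\nu_j\le\delta<s/3$, so that $\delta^{-1}\lesssim e^j$. Put
$\kappa:=e^{-\delta\nu_j/2}$ and
$\cS g:=\sum_{0<|k|<\nu_j}\hat g_ke^{ik\cdot\theta}/(ik\cdot\al)$. For
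$\delta<s'\le s$,
\[
  \|\cS g\|_{s'-\delta}\lesssim\delta^{-d}e^j\|g\|_{s'},\qquad
  \|g-\<g\>-\p_\al\cS g\|_{s'-\delta}\lesssim\delta^{-d}\kappa\|g\|_{s'}.
\]
Take $\zeta:=\zeta_0-\cS(U^TF)$, where the constant $\zeta_0$ is determined by
$\<S\zeta+V^TF\>=0$, and $\xi:=\cS(S\zeta+V^TF)$. Up to constants and fixed powers
of $e^j$, we have the following bounds on $\T_{s-3\delta}$. The maps $\xi$, $\zeta$,
their derivatives, and $DF$ are bounded by $\ep$. The two brackets above are
bounded by $\kappa\ep$. By \eqref{Omega}, $\Omega$ is bounded by $\ep+\kappa$.
Finally, $\cF_H(K+\Delta)=F+\cL\Delta+O(|\Delta|^2)$. So there are $c=c(d)\ge1$ and
$j_*\ge4$, independent of $\delta$ and $r$, such that for $j\ge j_*$
\begin{equation}\label{step}
  \|\Delta\|_{s-3\delta,1}\le e^{cj}\ep,\qquad
  \|\cF_H(K+\Delta)\|_{s-3\delta}\le e^{cj}(\ep+\kappa)\ep,
\end{equation}
the latter provided that $\|K+\Delta-K_*\|_{s-3\delta,1}\le2\eta$. Note that
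$\Delta$ is real.

\emph{Iteration.} Let $j_0:=j_*+\gamma(r/(192c))$,
$j_{i+1}:=\lfloor3j_i/2\rfloor$, and $\delta_i:=8cj_i/\nu_{j_i}$, so that
$\kappa_i=e^{-4cj_i}$. For $i\ge1$ we have $j_i\le4(j_i-j_{i-1})$, and thus
$j_i/\nu_{j_i}\le4\sum_{j_{i-1}<l\le j_i}1/\nu_l$. Hence the total loss of width is
\[
  3\sum_{i\ge0}\delta_i\le96c\,\tau_{j_0}\le r/2.
\]
Choose $C$ so that $E(r)\ge e^{4cj_0}$, and put
$\lambda:=E(r)\|\cF_H(K)\|_r\le1$. If the error before step $i$ satisfies
$\ep_i\le\lambda e^{-4cj_i}$, as it does for $i=0$, then \eqref{step} gives
$\ep_{i+1}\le2\lambda e^{-7cj_i}\le\lambda e^{-4cj_{i+1}}$. The corrections add up
to at most $\lambda\sum_ie^{-3cj_i}\le\eta\lambda$ if $j_*$ is large. So all steps
are legitimate, and the limit $K'$ has the required properties.
\end{proof}

\section{The invariant torus theorem}

\subsection{Preliminaries}

A vector field $X$ on $\T^d$ \emph{has rotation vector $\al$} if
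$\int X\,d\mu=\al$ for some $X$-invariant probability measure $\mu$. For a
diffeomorphism $\Phi$, the relation $X=\Phi_*\al$ means $\p_\al\Phi=X\circ\Phi$. In
that case every smooth solution $\id+u$ of this equation, with $u$ periodic, is the
composite of $\Phi$ with a translation. Following Ma\~n\'e \cite{Man}, we put
$H_X(\theta,I):=\frac12I\cdot I+I\cdot X(\theta)$.

\begin{lemma}\label{mane}
Let $X$ have rotation vector $\al$. If $K=(\varphi,v)$ is smooth, $\varphi$ is a
diffeomorphism, and $\cF_{H_X}(K)=0$, then $X=\varphi_*\al$.
\end{lemma}

\begin{proof}
By \eqref{Omega}, $\Omega=0$. So $w:=v\circ\varphi^{-1}$ is the sum of a constant
$c$ and a gradient. Moreover, $H_X(\theta,w(\theta))$ equals a constant $H^0$, and
$X+w=\varphi_*\al$. Integrating against $\mu$, and against the image $\mu'$ of Haar
measure under $\varphi$, we get
\[
  c\cdot\al+\tfrac12\int w\cdot w\,d\mu=H^0=c\cdot\al-\tfrac12\int w\cdot w\,d\mu' .
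\]
Hence $w=0$.
\end{proof}

\subsection{The main theorem}

We call $H_0$ a \emph{Kolmogorov normal form} if $H_0=\al\cdot I+O(|I|^2)$ and
$\<\p_I^2H_0(\cdot,0)\>$ is invertible.

\begin{theorem}[Invariant torus theorem]\label{main}
Let $\fM$ be a weight matrix satisfying the tower condition. The following are
equivalent:
\begin{enumerate}
\item Equation \eqref{coh} has a solution in $\cB^{\{\fM\}}$ for every
$g\in\cB^{\{\fM\}}$.
\item $\Lambda$ is a multiplier.
\item For every Kolmogorov normal form $H_0\in\cB^{\{\fM\}}$ and all $M\in\fM$,
$\rho>0$ there are $\dot M\in\fM$ and $\sigma,\ep_0,C>0$ such that, if
$\|H-H_0\|_{M,\rho}\le\ep_0$, then $\cF_H(K)=0$ for some $K$ with
$\|K-K_*\|_{\dot M,\sigma}\le C\|H-H_0\|_{M,\rho}$.
\item For all $M\in\fM$, $\rho>0$ there is $\ep_0>0$ such that each vector field
$X$ with rotation vector $\al$ and $\|X-\al\|_{M,\rho}\le\ep_0$ equals $\Phi_*\al$
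for a diffeomorphism $\Phi$ of class $\cB^{\{\fM\}}$.
\end{enumerate}
The tower condition is needed only for $(2)\Rightarrow(3)$.
\end{theorem}

\begin{proof}
$(1)\Leftrightarrow(2)$ is Proposition \ref{linear}.

$(2)\Rightarrow(3)$ Let $f:=H-H_0$, $\ep:=\|f\|_{M,\rho}\le1$, and $r_j:=2^{-j}$.
For large $j$ let $P_j$ and $f_j$ be the approximations of $H_0$ and $f$ given by
Lemma \ref{approx} for $r=4r_j$. Put
\[
  \tilde P_j(\theta,I):=P_j(\theta,I)-P_j(\theta,0)-\p_IP_j(\theta,0)\cdot I+\al\cdot I.
\]
Then $\cF_{\tilde P_j}(K_*)=0$, and $\tilde P_j\to H_0$ in $C^3$ at real points.
The derivatives up to order $3$ of $\tilde P_j$ and of $\tilde P_j+f_j$ are bounded
on $W_{4r_j}$ by a constant $L$ independent of $j$ and $f$. Let $\eta$ and $E$ be
given by Proposition \ref{newton} for this $L$ and $Q:=\<\p_I^2H_0(\cdot,0)\>$. By
Proposition \ref{key}, $E$ is defined and is a multiplier.

Fix $j_1$ such that $|\<\p_I^2\tilde P_j(\cdot,0)\>-Q|\le\eta/2$ for $j\ge j_1$.
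Set $G_{j_1}:=\tilde P_{j_1}$, $K_{j_1}:=K_*$, and $G_j:=\tilde P_j+f_j$ for
$j>j_1$. Suppose that $K_j$ is real, $\cF_{G_j}(K_j)=0$, and
$x_j:=\|K_j-K_*\|_{r_j,1}\le\eta$. Then
$\cF_{G_{j+1}}(K_j)=\nabla(G_{j+1}-G_j)\circ K_j$, and
$\nabla(\tilde P_{j+1}-\tilde P_j)$ vanishes on $I=0$. Therefore Lemma
\ref{approx} gives
\[
  E(r_j)\|\cF_{G_{j+1}}(K_j)\|_{r_j}\le(\ep+x_j)\phi(r_j)
\]
with a negligible $\phi$ independent of $f$. If $\ep$ is small and the right-hand
side is at most $1$, Proposition \ref{newton} provides $K_{j+1}$ with
\[
  \cF_{G_{j+1}}(K_{j+1})=0,\qquad
  \|K_{j+1}-K_j\|_{r_{j+1},1}\le(\ep+x_j)\phi(r_j).
\]
It follows that $\ep+x_j\le\ep\prod_l(1+\phi(r_l))\lesssim\ep$. So the construction
never stops if $\ep$ is small. The limit $K$ of the $K_j$ satisfies $\cF_H(K)=0$,
and Lemma \ref{sum} yields the estimate.

$(3)\Rightarrow(4)$ Apply (3) to $H_X$, which is a small perturbation of
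$\al\cdot I+\frac12I\cdot I$, and use Lemma \ref{mane}.

$(4)\Rightarrow(1)$ Let $g\in\cB^{\{\fM\}}$ have mean zero. As $\ep\to0$, the
fields $X:=\al/(1+\ep g)$ tend to $\al$ in some $\cB^M_\rho$. They preserve
$(1+\ep g)\,d\theta$ and have rotation vector $\al$. So $X=\Phi_*\al$ for some
$\ep>0$, with $\Phi^{-1}=\id+w$ of class $\cB^{\{\fM\}}$. The relation
$D(\Phi^{-1})X=\al$ reads $\p_\al w=\ep g\al$.
\end{proof}

\subsection{Applications}

Example \ref{ex} gives at once:

\begin{corollary}
Conditions \emph{(1)--(4)} of Theorem \ref{main} are equivalent in $\cB^{\{M\}}$
for every derivation closed non-quasianalytic weight sequence $M$.
\end{corollary}

Next let $\omega:[0,\infty)\to[0,\infty)$ be continuous, increasing, and concave,
with $\omega(0)=0$, $\log t=o(\omega(t))$, and $\omega(e^t)$ convex. Let
$\cB^{\{\omega\}}$ be the associated Roumieu class \cite{BMT}. On $\T^d$ it consists
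of the functions with $|\hat g_k|\lesssim e^{-s\omega(|k|)}$ for some $s>0$. It is
non-quasianalytic if $\int_1^\infty t^{-2}\omega(t)\,dt<\infty$, which forces
$\omega(t)=O(t/\log t)$.

\begin{corollary}
Suppose that $\omega(t)=O(t/\log^{(p)}t)$ for some $p$. Then each of the statements
\emph{(3)} and \emph{(4)} holds in $\cB^{\{\omega\}}$ if and only if
$\log\Psi(t)=o(\omega(t))$.
\end{corollary}

\begin{proof}
Since $\omega$ is concave and $\omega(t)=o(t)$, there is a weight matrix $\fM$ in
our sense with $\cB^{\{\omega\}}=\cB^{\{\fM\}}$; see \cite{RS2}. This class contains
the one defined by $k!(\log^{(p)}k)^k$. So some $M\in\fM$ satisfies
$\mu^*_k\ge m_k^{1/k}\gtrsim\log^{(p)}k$; cf.\ \cite[Section 3.1]{RS1}. After
discarding the smaller members, $\fM$ satisfies the tower condition. Testing with
$\hat g_k=e^{-s\omega(|k|)}$ for all $s>0$ shows that (1) implies
$\log\Psi=o(\omega)$, and the converse is clear.
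\end{proof}

For $\omega(t)=t^{1/s}$ this closes the gap in \cite{BF1}. For Denjoy's
quasianalytic class $M_k=k!(\log k)^k$ the optimal condition is
$\log\Psi(t)=o(t/\log t)$.

\section{Characterization of the classes}

\begin{theorem}\label{char}
Let $M$ be a derivation closed weight sequence, $\fM=\{M\}$, and $d\ge2$. With the
numbering of Theorem \ref{main}, the following are equivalent:
\begin{enumerate}
\item[(a)] $M$ satisfies the tower condition.
\item[(b)] $(1)$ implies $(3)$ for every non-resonant $\al\in\R^d$.
\item[(c)] $(1)$ implies $(4)$ for every non-resonant $\al\in\R^d$.
\end{enumerate}
\end{theorem}

Only (c)$\Rightarrow$(a) remains to be shown, so we assume from now on that the
tower condition fails. Then the class looks analytic over very long ranges of
frequencies. We shall place many weak resonances in each of these ranges.

\subsection{The frequency vector}

For each $n\ge1$ there are arbitrarily large $k_n$ such that, with
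$\bar k_n:=k_n^{[n^2+2]}$ and $r_n:=1/\mu^*_{k_n}$, we have
$\mu^*_{\bar k_n}<2/r_n$ and $r_n>1/k_n$. Consequently,
\begin{equation}\label{hn}
  h_m(r_n)\ge k_n^{-k_n},\qquad h_m(t)\le(2t/r_n)^{\bar k_n},\qquad
  \Gamma_m(r_n/2)\ge\bar k_n.
\end{equation}
We define powers of two $4=q_1<q_2<\cdots$ in stages. At stage $n$ choose
$k_n\ge n$ large, exceeding all $q_j$ defined so far, and such that
$nr_n\le2^{-n}r_{n-1}$ (where $r_0:=1$). Continue by the rule $q_{j+1}:=q_j^3$ up to
the first $j$ with $q_j\ge k_n^3$; then $q_j\le k_n^9$. For this and the following
$n^2-1$ indices, which we call \emph{active}, put
\[
  q_{j+1}:=2^{\lceil r_nq_j/n\rceil}.
\]
Let $\bar q_n$ be the last term so defined. For large $k_n$ we always have
$q_{j+1}\ge q_j^3$, since $r_nq_j/n\ge q_j^{1/3}$ for active $j$. Moreover,
$2^{\bar q_n}\le\bar k_n$. Put
\[
  a:=\sum_j1/q_j,\qquad\al:=(1,a,\beta).
\]
Here $\beta\in\R^{d-2}$ is chosen so that $|k\cdot\al|\gtrsim|k|^{-d-1}$ whenever the
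last $d-2$ entries of $k$ do not all vanish; almost every $\beta$ will do.

\begin{lemma}\label{freq}
$\Lambda$ is a multiplier, $\sum_l1/\nu_l<\infty$, and $\tau_{\bar q_n}=o(r_n)$.
\end{lemma}

\begin{proof}
The partial sums of $a$ have odd numerators. Hence
$\operatorname{dist}(la,\Z)\ge1/(2q_{j+1})$ for $0<|l|<q_{j+1}$. So for each $k\ne0$
either $|k\cdot\al|^{-1}\lesssim|k|^{d+1}$, or there is an active $j$, of some stage
$n$, with
\begin{equation}\label{active}
  |k|\ge q_j\quad\text{and}\quad-\log|k\cdot\al|\le3r_nq_j/n.
\end{equation}
The vectors of the first kind contribute $O(r^{-d-1})$ to $\Lambda(r)$. Those in
\eqref{active} contribute at most $1$ if $r\ge3r_n/n$, and at most $e^{\bar k_n}$
otherwise. Fix $A>0$. If $r<3r_n/n$ and $n\ge24A$, then
$e^{\bar k_n}h_m(Ar)\le h_m(4Ar)$, by \eqref{hGa} and \eqref{hn}. The finitely many
other stages contribute a constant. So $\Lambda$ is a multiplier.

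Likewise, either $1/\nu_l\lesssim e^{-l/(d+1)}$, or $1/\nu_l\le1/q_j$ and
$l\le3r_nq_j/n$ for an active $j$. Thus stage $n$ contributes at most $3nr_n$ to
$\sum_l1/\nu_l$, and only through indices $l<\bar q_n/2$. Therefore the series
converges, and
\[
  \tau_{\bar q_n}\lesssim\sum_{l\ge\bar q_n/2}\frac1{\nu_l}
  \lesssim e^{-\bar q_n/(2d+2)}+2^{-n}r_n=o(r_n).\qedhere
\]
\end{proof}

\subsection{The vector fields}

Analytic suspensions are well known, cf.\ \cite{KP}. We need constants that do not
depend on the width of the strip.

\begin{lemma}\label{susp}
There are $\delta_0,C>0$ with the following property. Let $\vt\in[0,1]$ and $y\ge5$.
Let $f$ be real holomorphic on $|\Im x|<y$, with $f-\id$ $2\pi$-periodic and
$|f(x)-x-2\pi\vt|\le\delta\le\delta_0$. Then $f$ is the time-$2\pi$ map of an
equation $\dot x=V(t,x)$, where $V$ is real holomorphic on $|\Im t|<1$,
$|\Im x|<y-4$, $2\pi$-periodic in both variables, and $|V-\vt|\le C\delta$.
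\end{lemma}

\begin{proof}
Let $R(x):=x+2\pi\vt$. Consider more generally $f_t=R\circ(\id+u_t)$, where $u$ is
real holomorphic and bounded by $\ep$ for $|\Re t|<1$, $|\Im t|<b\le2$, and $x$ in a
strip. Put
\[
  c_t(x):=\frac1{2\pi i}\int_{-ib}^{ib}\frac{u_s(x)e^{-(s-t)^2}}{s-t}\,ds,\qquad
  g_t(x):=\sum_{l\in\Z}c_{t-2\pi l}(R^{l-1}x),
\]
the latter for $0<\Re t<2\pi$. By deforming the path, $g$ extends to
$-1<\Re t<2\pi+1$, $|\Im t|<b-\sigma$, where $|g|\lesssim\ep/\sigma$. It is real, and
the jump relation for Cauchy integrals gives $g_{t+2\pi}-g_t\circ R=u_t$. Hence, if
$\ep/\sigma^2$ is small,
\[
  (\id+g_t)\circ f_t\circ(\id+g_{t+2\pi})^{-1}=R+O(\ep^2/\sigma^2)
\]
on a strip narrower by $\sigma$. Start with $f_t=f$ and $b=2$, and iterate with
$\sigma=2^{-l-3}$ at step $l\ge0$. For small $\delta_0$ the composites converge to
maps $G_t=\id+O(\delta)$, defined for $-1<\Re t<2\pi+1$, $|\Im t|<3/2$,
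$|\Im x|<y-1$, with $G_t\circ f=R\circ G_{t+2\pi}$. Then $F_t:=G_t+\vt t$ satisfies
$F_{t+2\pi}=F_t\circ f$. So $(\p_tF_t)\circ F_t^{-1}=\vt+O(\delta)$ is periodic in $t$,
and its time-$2\pi$ map is $G_0\circ f\circ G_0^{-1}$. Its pull-back by $G_0$ is the
required $V$.
\end{proof}

For irrational $\vt$ let
\[
  B(\vt):=\int_1^\infty\max_{1\le l\le t}
  \log\frac1{\operatorname{dist}(l\vt,\Z)}\,\frac{dt}{t^2}.
\]
Up to a uniformly bounded term, this is the Bruno sum $\sum_l(\log Q_{l+1})/Q_l$
over the denominators of the convergents of $\vt$. We use the following theorem of
Bruno and of Buff and Ch\'eritat \cite{BC}: \emph{if $B(\vt)<\infty$, then
$P(z)=e^{2\pi i\vt}z+z^2$ has a Siegel disk, whose conformal radius is at most
$Ce^{-B(\vt)}$ with an absolute constant $C$.} The passage from $P$ to a circle map
in the next proof is modeled on \cite{PM}.

\begin{lemma}\label{fields}
For large $n$ there is a real analytic diffeomorphism $\Phi_n$ of $\T^d$ such that:
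\begin{enumerate}
\item $X_n:=(\Phi_n)_*\al$ satisfies $\|X_n-\al\|_{nr_n/40}\le e^{-k_n^2}$.
\item $\Phi_n$ has no holomorphic extension to $\T_{1/k_n^3}$ with $|D\Phi_n-1|<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q\ge k_n^3$ be the first active $q_j$ of stage $n$. Write $qa=p+\vt$ with an
integer $0\le p\le q$ and $0<\vt<1$. By Lemma \ref{freq}, $B(\vt)<\infty$. For each
active $j$ of stage $n$, the integer $l_j:=q_j/q$ satisfies
$\operatorname{dist}(l_j\vt,\Z)\le q_{j+1}^{-1/2}\le e^{-r_nq_j/(3n)}$. So each of the
$n^2$ disjoint intervals $[l_j,2l_j]$ contributes at least $qr_n/(6n)$ to $B(\vt)$.
If $R$ is the conformal radius of the Siegel disk, then for large $n$
\[
  Y:=\log\frac1{4R}\ge\frac{nqr_n}7\ge\frac{nk_n^2}7.
\]

Let $\psi$ map the unit disk conformally onto the Siegel disk, with $\psi(0)=0$.
Then $P(\psi(z))=\psi(e^{2\pi i\vt}z)$. The map $\psi$ does not extend to a larger
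disk, for otherwise the boundary of the Siegel disk would lie in the Fatou set. By
Koebe's theorem, the invariant set $Z:=\psi(\{|z|\le\frac12\})$ lies in
$\{|z|\le2R\}$. Let $\chi:\{|z|>1\}\to\C\setminus Z$ be conformal with
$\chi(\infty)=\infty$. It extends analytically across the unit circle, and
$|\chi(z)|\le2R|z|$. Since $P$ is injective on $|z|<\frac12$, the map
$\chi^{-1}\circ P\circ\chi$ is univalent on $1<|z|<e^Y$, and by reflection on
$e^{-Y}<|z|<e^Y$. Lift this map and $\chi^{-1}(\psi(z/2))$ through $z=e^{ix}$ to
maps $f$ and $\ell$ with $f(\ell(x))=\ell(x+2\pi\vt)$.

The map $\ell$ has no extension to $|\Im x|<1$ with $|\ell'-1|<1$. Indeed, such an
extension would preserve the sign of $\Im x$, and then
$\psi(e^{ix}/2)=\chi(e^{i\ell(x)})$ would extend $\psi$ to $|z|<e/2$.

By Koebe's theorem, $|f''/f'|\le4$ on $|\Im x|\le Y-1$. This function is periodic
with mean zero, hence $O(e^{-Y/2})$ on $|\Im x|\le Y/2$. Both $f'-1$ and
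$f-\id-2\pi\vt$ have real zeros. So $|f-\id-2\pi\vt|\le e^{-Y/3}$ on this strip. Let
$V$ be given by Lemma \ref{susp}, and put
\[
  X_n(t,x,\theta'):=\Big(1,\ \frac{V(t,qx-pt)+p}q,\ \beta\Big).
\]
Then (1) holds for large $n$, because $2q\cdot nr_n/40\le Y/2-4$. Let $f^t$ be the
flow of $V$ from time $0$ to time $t$. Then $\ell_t(x):=f^t(\ell(x-\vt t))$ is
$2\pi$-periodic in $t$, and $X_n=(\Phi_n)_*\al$ with
\[
  \Phi_n(t,x,\theta'):=\Big(t,\ \frac{\ell_t(qx-pt)+pt}q,\ \theta'\Big).
\]
Restricting to $t=0$, we obtain (2) from the property of $\ell$ shown above.
\end{proof}

\subsection{Proof of Theorem \ref{char}}

By Lemma \ref{freq} and Proposition \ref{linear}, $\al$ satisfies (1). We show
that it violates (4).

\begin{claim*}
There is no $\sigma>0$ for which the equations
$\p_\al(\id+u_n)=X_n\circ(\id+u_n)$, $n$ large, have solutions with
$\sup_n\|u_n\|_{M,\sigma}<\infty$.
\end{claim*}

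Suppose that they do. After a translation, $\<u_n\>=0$. Every $C^\infty$ limit point
$u$ of $(u_n)$ satisfies $\p_\al u=0$, so $u_n\to0$ in $C^1$. Apply Lemma
\ref{approx} to $u_n$, and let $\tilde u_n$ be the approximation for a dyadic $r$
with $r_n/16\le Cr\le r_n/8$. By \eqref{hn},
\[
  \|\tilde u_n-u_n\|_{C^1(\T^d)}\lesssim
  \sum_{l\ge0}(2^{-l}r)^{-C}h_m(2^{-l}r_n/8)\lesssim r^{-C}4^{-\bar k_n}.
\]
The $\tilde u_n$ are uniformly bounded in $C^2$ on $\T_r$, and $r\to0$. Hence
$K_n:=(\id+\tilde u_n,0)$ satisfies $\|K_n-K_*\|_{r,1}\to0$. The error
$\cF_{H_{X_n}}(K_n)$ is bounded on $\T_r$ and is $O(r^{-C}4^{-\bar k_n})$ on $\T^d$.
By the three lines theorem it is $O(r^{-C}2^{-\bar k_n})$ on $\T_{r/2}$.

By Lemma \ref{fields}(1), the $H_{X_n}$ satisfy the hypotheses of Proposition
\ref{newton} on $W_r$, with $Q=1$ and a fixed $L$. By Lemma \ref{freq},
$\log E(r/2)\lesssim\bar q_n$. Since $1/r\lesssim\bar q_n$ and
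$\bar k_n\ge2^{\bar q_n}$, the proposition applies with $r/2$ in place of $r$ for
large $n$. It yields an invariant torus $(\varphi,v)$ with
$\|D\varphi-1\|_{r/4}\le\frac12$. By Lemma \ref{mane}, $X_n=\varphi_*\al$, so
$\varphi$ is the composite of $\Phi_n$ with a real translation. As $r/4>1/k_n^3$,
this contradicts Lemma \ref{fields}(2) and proves the claim.

Fix $\rho>0$. Let $\cX$ be the closure in $\cB^M_\rho$ of the set of fields
$\Theta_*\al$, where $\Theta$ is a real analytic diffeomorphism; these belong to
$\cB^M_\rho$ by \eqref{cauchy}. Passing to weak limits of invariant measures, we see
that all $X\in\cX$ have rotation vector $\al$. For an integer $N\ge1$ let $\cX_N$
consist of the $X\in\cX$ for which $\p_\al(\id+u)=X\circ(\id+u)$ has a solution with
$\|u\|_{M,N}\le N$. This set is closed, by the Arzel\`a--Ascoli theorem.

Suppose that $\cX_N$ has an interior point in $\cX$. We may take it of the form
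$\Theta_*\al$. By Lemma \ref{fields}(1),
$\|\Theta_*X_n-\Theta_*\al\|_{r_n/\rho}\lesssim e^{-k_n^2}$ for large $n$. By
\eqref{cauchy} and \eqref{hn}, $\Theta_*X_n\to\Theta_*\al$ in $\cX$. So
$\Theta_*X_n\in\cX_N$ for large $n$. Composing the corresponding solutions with
$\Theta^{-1}$ contradicts the claim.

By Baire's theorem, $\cX\setminus\bigcup_N\cX_N$ is dense in $\cX$. In particular,
arbitrarily close to $\al$ in $\cB^M_\rho$ there are vector fields with rotation
vector $\al$ that are not linearizable in $\cB^{\{M\}}$. \qed

\begin{thebibliography}{99}

\bibitem{AC} F.~Argentieri and L.~Corsi, \emph{On the linearization of analytic
diffeomorphisms of the torus}, arXiv:2404.04410.

\bibitem{Bou} A.~Bounemoura, \emph{Optimal linearization of vector fields on the
torus in non-analytic Gevrey classes}, Ann. Inst. H. Poincar\'e C \textbf{39}
(2022), arXiv:2006.05673.

\bibitem{BF1} A.~Bounemoura and J.~F\'ejoz, \emph{KAM, $\alpha$-Gevrey regularity
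and the $\alpha$-Bruno--R\"ussmann condition}, Ann. Sc. Norm. Super. Pisa Cl. Sci.
\textbf{19} (2019), arXiv:1705.06909.

\bibitem{BF2} A.~Bounemoura and J.~F\'ejoz, \emph{Hamiltonian perturbation theory
for ultra-differentiable functions}, Mem. Amer. Math. Soc. \textbf{270} (2021),
arXiv:1710.01156.

\bibitem{BMT} R.~W. Braun, R.~Meise, and B.~A. Taylor, \emph{Ultradifferentiable
functions and Fourier analysis}, Results Math. \textbf{17} (1990), 206--237.

\bibitem{BC} X.~Buff and A.~Ch\'eritat, \emph{Upper bound for the size of quadratic
Siegel disks}, Invent. Math. \textbf{156} (2004), 1--24.

\bibitem{Dyn} E.~M. Dyn'kin, \emph{Pseudoanalytic extension of smooth functions.
The uniform scale}, Amer. Math. Soc. Transl. (2) \textbf{115} (1980), 33--58.

\bibitem{Hor} L.~H\"ormander, \emph{An introduction to complex analysis in several
variables}, 3rd ed., North-Holland, 1990.

\bibitem{Kol} A.~N. Kolmogorov, \emph{On conservation of conditionally periodic
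motions for a small change in Hamilton's function}, Dokl. Akad. Nauk SSSR
\textbf{98} (1954), 527--530.

\bibitem{Kom} H.~Komatsu, \emph{The implicit function theorem for
ultradifferentiable mappings}, Proc. Japan Acad. Ser. A \textbf{55} (1979), 69--72.

\bibitem{KP} S.~Kuksin and J.~P\"oschel, \emph{On the inclusion of analytic
symplectic maps in analytic Hamiltonian flows and its applications}, Seminar on
Dynamical Systems, Birkh\"auser, 1994, 96--116.

\bibitem{LGJV} R.~de~la Llave, A.~Gonz\'alez, \`A.~Jorba, and J.~Villanueva,
\emph{KAM theory without action-angle variables}, Nonlinearity \textbf{18} (2005),
855--895.

\bibitem{LG} J.~Lopes Dias and J.~P. Gaiv\~ao, \emph{Linearization of Gevrey flows
on $\T^d$ with a Brjuno type arithmetical condition}, J. Differential Equations
\textbf{267} (2019), 7167--7212.

\bibitem{Man} R.~Ma\~n\'e, \emph{On the minimizing measures of Lagrangian dynamical
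systems}, Nonlinearity \textbf{5} (1992), 623--638.

\bibitem{Mos} J.~Moser, \emph{A rapidly convergent iteration method and non-linear
differential equations. II}, Ann. Scuola Norm. Sup. Pisa \textbf{20} (1966),
499--535.

\bibitem{PM} R.~P\'erez-Marco, \emph{Fixed points and circle maps}, Acta Math.
\textbf{179} (1997), 243--294.

\bibitem{Pet} H.-J. Petzsche, \emph{On E.~Borel's theorem}, Math. Ann. \textbf{282}
(1988), 299--313.

\bibitem{Pop} G.~Popov, \emph{KAM theorem for Gevrey Hamiltonians}, Ergodic Theory
Dynam. Systems \textbf{24} (2004), 1753--1786.

\bibitem{RS1} A.~Rainer and G.~Schindl, \emph{Extension of Whitney jets of
controlled growth}, Math. Nachr. \textbf{290} (2017), 2356--2374.

\bibitem{RS2} A.~Rainer and G.~Schindl, \emph{On the extension of Whitney
ultrajets, II}, Studia Math. \textbf{250} (2020), 283--295.

\bibitem{Rus} H.~R\"ussmann, \emph{Invariant tori in non-degenerate nearly
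integrable Hamiltonian systems}, Regul. Chaotic Dyn. \textbf{6} (2001), 119--204.

\bibitem{Yoc} J.-C. Yoccoz, \emph{Analytic linearization of circle
diffeomorphisms}, Lecture Notes in Math. 1784, Springer, 2002, 125--173.

\end{thebibliography}

\end{document}
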